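\documentclass[11pt]{article}

\title{Two closed characteristics without the contact condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\hel}{\op{hel}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
Consider a closed hypersurface in a symplectic four-manifold on which the symplectic form is exact. We show that almost every level of any thickening of it has at least two closed characteristics, and that this persists under small perturbations of the level. In particular, the exceptional levels lie in a closed set of measure zero. This removes the contact hypothesis from the theorem of Cristofaro-Gardiner and Hutchings on two Reeb orbits. We also show that on almost every level, either all characteristics are closed, or the actions of null-homologous combinations of closed characteristics are dense in $\R$. The proofs use min-max values in Seiberg-Witten Floer homology.
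\end{abstract}

\section{Statement of results}

Throughout, $Y$ is a closed connected oriented three-manifold. Let $\lambda$ be a 1-form on $Y$ such that $d\lambda$ vanishes nowhere. The leaves of the oriented line field $\op{Ker}(d\lambda)$ are the {\em characteristics\/} of $\lambda$. A {\em closed characteristic\/} is a compact leaf $\gamma$, and its {\em action\/} is $\int_\gamma\lambda$. When $\lambda$ is a contact form, the closed characteristics are the embedded Reeb orbits.

Taubes \cite{T1} proved that a contact form on $Y$ has at least one closed characteristic, and Cristofaro-Gardiner and Hutchings \cite{CGH} raised this to two. It is now known that there are two or infinitely many; see \cite{CGHP,CDR} for nondegenerate forms, \cite{CGHHL} for torsion Chern class, and the preprints \cite{LL,Birk} for the general case. Without the contact condition there may be none. This happens for the horocycle flow, and even for a smooth hypersurface in $\R^4$ \cite{Seif}. One can therefore only hope for a statement about most members of a family.

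Define a {\em thickening\/} to be a smooth family $\{\lambda_s\}_{s\in I}$ of 1-forms, indexed by an open interval, with
\[
\dot\lambda_s\wedge d\lambda_s>0,\qquad\text{where }\dot\lambda_s=\partial_s\lambda_s.
\]
This says that $\Omega=ds\wedge\dot\lambda_s+d\lambda_s$ is a symplectic form on $I\times Y$. Every $\lambda$ with $d\lambda$ nowhere zero belongs to a thickening. Our main result is the following.

\begin{theorem}
\label{thm:two}
Let $\{\lambda_s\}_{s\in I}$ be a thickening. For almost every $s\in I$, every 1-form in some $C^\infty$ neighborhood of $\lambda_s$ has at least two closed characteristics. In particular, the set of $s$ for which $\lambda_s$ has fewer than two closed characteristics lies in a closed subset of $I$ of measure zero.
\end{theorem}

If $\lambda$ is a contact form, then $\lambda_s=e^s\lambda$ is a thickening whose members all have the same characteristics. So Theorem~\ref{thm:two} contains the main theorem of \cite{CGH}. In the same way it gives two closed orbits for every stable Hamiltonian structure with exact 2-form; compare \cite{HT1}. In Hamiltonian terms it reads:

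\begin{corollary}
\label{cor:ham}
Let $H$ be a smooth proper function on a symplectic four-manifold $(X,\Omega)$, and suppose that $\Omega$ is exact on each regular level of $H$. Then for all $s$ outside a closed set of measure zero, every component of $H^{-1}(s)$ contains at least two closed Hamiltonian orbits.
\end{corollary}

This applies, for example, to every smooth proper Hamiltonian on the cotangent bundle of a surface, with no convexity assumption.

The almost existence theorem of Hofer-Zehnder and Struwe \cite{HZ,St} gives one closed orbit on almost every compact regular level in $\R^{2n}$. It extends to other manifolds under a finiteness assumption on the Hofer-Zehnder capacity \cite{MS,Gi}. The closest earlier result is due to Prasad \cite[Thm.\ 3]{Pr}, who found two closed orbits on almost every compact regular level in $\R^4$. His argument uses closed holomorphic curves. It also covers bounding levels in exact manifolds which embed in a closed rational symplectic four-manifold with $b^+=1$. Theorem~\ref{thm:two} needs no ambient manifold. Even in $\R^4$ it strengthens Prasad's conclusion, by the persistence under perturbation and by confining the exceptional levels to a closed null set.

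\begin{remark}
The number two is optimal, as irrational ellipsoids show, and ``almost every'' cannot be replaced by ``every'', by the examples above. Exactness is also needed. Zehnder's torus (see \cite{Gi}) is a non-exact family with no closed characteristics. For a family with exactly one on every level, take a closed 1-form on $T^2$ with rationally independent periods and a single, degenerate, zero. The time one map of the dual area-preserving flow has exactly one periodic point; now multiply its mapping torus by an interval.
\end{remark}

The proof also gives information about the actions. Let $\mathcal P(\lambda)\subset\R$ be the group of sums $\sum_in_i\int_{\gamma_i}\lambda$, where the $\gamma_i$ are closed characteristics and the $n_i$ are integers with $\sum_in_i[\gamma_i]=0$ in $H_1(Y;\R)$. This group depends only on $d\lambda$.

\begin{theorem}
\label{thm:dense}
Let $\{\lambda_s\}_{s\in I}$ be a thickening. For almost every $s$, either all characteristics of $\lambda_s$ are closed, or $\mathcal P(\lambda_s)$ is dense in $\R$. For such $s$, if the closed characteristics span a subspace of $H_1(Y;\R)$ of dimension $q$, then there are at least $q+2$ of them.
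\end{theorem}

For contact forms, compare \cite[Thm.\ 1.3]{CGH} and \cite{CGM}.

\begin{remark}
The strongest statement one could expect is that almost every level has two or infinitely many closed characteristics. Prasad \cite{Pr} asks this for $\R^4$. We have not been able to prove it.
\end{remark}

The method combines several known ideas. Min-max values for the Seiberg-Witten equations with a large parameter $r$ come from Taubes \cite{T1}, who also studied them for non-contact forms \cite{T2}; see also \cite{CGHR}. The use of monotonicity in $s$ is Struwe's \cite{St}, and letting $s$ vary along a flow line is analogous to the adiabatic neck stretching of \cite{FH,Pr}. Our compactness argument follows Ginzburg-Landau theory \cite{JS,PPS}. The final comparison of linear with sublinear growth is that of \cite{CGH}. What makes these fit together is an energy inequality valid for all configurations, not just solutions (Lemma~\ref{lem:energy}).

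\section{Configurations and closed characteristics}

\subsection{The local setting}
\label{sec:setting}

The {\em helicity\/} of $\lambda$ is $\hel(\lambda)=\int_Y\lambda\wedge d\lambda$. In a thickening, $\frac{d}{ds}\hel(\lambda_s)=2\int_Y\dot\lambda_s\wedge d\lambda_s>0$, so the helicity vanishes at most once. Reversing both the orientation of $Y$ and the sign of $s$ gives a thickening with the opposite helicity. It therefore suffices to prove the theorems for $s$ near a given $s_*$ with $\hel(\lambda_{s_*})>0$.

Write $\lambda_*=\lambda_{s_*}$ and $\nu_*=\dot\lambda_{s_*}$. Since $\nu_*\wedge d\lambda_*>0$, we can fix a metric with $|\nu_*|=1$ and $*d\lambda_*=\nu_*$. For any $\lambda$ put $V=*d\lambda$. Viewed as a vector field, $V$ directs the characteristics. Fix an integer $m\ge3$, large enough for Lemma~\ref{lem:degree}, and a small $\epsilon_0>0$. Define sets of smooth 1-forms
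\[
\NN=\{\|\lambda-\lambda_*\|_{C^m}<\epsilon_0\},\qquad
\CC=\{\|\nu-\nu_*\|_{C^1}<\epsilon_0\}.
\]
We take $\epsilon_0$ so small that for $\lambda\in\NN$ and $\nu\in\CC$,
\[
\tfrac12\le|V|\le2,\qquad \langle\nu,V\rangle\ge\tfrac12|V|,\qquad \hel(\lambda)\ge\tfrac12\hel(\lambda_*).
\]
Let $\NN'$ and $\CC'$ be the balls of half the radius. Shrink $I$ so that $\lambda_s\in\NN'$ and $\dot\lambda_s\in\CC'$ for all $s\in I$. The letter $C$ denotes constants depending only on the data fixed in this section.

An {\em orbit set\/} of $\lambda$ is a finite, possibly empty, sum of closed characteristics with positive integer coefficients. Lengths of closed characteristics of forms in $\NN$ have a uniform positive lower bound.

\subsection{The action functional}

Fix a spin-c structure $\mathfrak s$ with torsion first Chern class, and a spin-c connection $\nabla^0$ with flat determinant and Dirac operator $D_0$. We use the conventions of \cite{KM}, writing Clifford multiplication by a 1-form $\eta$ as $i\tau(\eta)$. Thus $\tau(\eta)$ is Hermitian and $\tau(\eta)\tau(\eta')=\langle\eta,\eta'\rangle+i\tau(*(\eta\wedge\eta'))$. Hermitian products are linear in the first slot.

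A {\em configuration\/} $\cc=(a,\psi)$ is a pair of a real 1-form and a spinor. It determines the connection $\nabla=\nabla^0+ia$, with Dirac operator $D=D_0-\tau(a)$, and a 1-form $Q$ defined by $\langle Q,\eta\rangle=\langle\tau(\eta)\psi,\psi\rangle$. We have $|Q|=|\psi|^2$ and the Weitzenb\"ock formula
\begin{equation}
\label{eqn:weitz}
D^2=\nabla^*\nabla+\tfrac14\op{scal}+\tau(*da).
\end{equation}
A gauge transformation $e^{i\xi}$ sends $(a,\psi)$ to $(a-d\xi,e^{i\xi}\psi)$.

For $r\ge1$ and $\lambda\in\NN$, define the gauge invariant functional
\[
\A(\cc)=-\frac1{2r}\int_Ya\wedge da-\int_Y\lambda\wedge da-\int_Y\langle D\psi,\psi\rangle,
\]
and put $G=*da+r(V-Q)$. The critical points of $\A$, called {\em solutions\/}, satisfy $G=0$ and $D\psi=0$. A {\em flow line\/} is a path of configurations with
\[
\dot a=-G,\qquad\dot\psi=-D\psi,
\]
where $r$ is fixed but $\lambda$ may depend on the time $t$. The {\em energy\/} and the {\em defect\/} of a configuration are
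\[
\E=\int_Y\left(|\nabla\psi|^2+r|Q-V|^2\right),\qquad
\delta=r^{-1}\|G\|_{L^2}^2+2\|D\psi\|_{L^2}^2.
\]
Along a flow line,
\begin{equation}
\label{eqn:dA}
\frac{d\A}{dt}=\delta-\int_Y\dot\lambda\wedge da.
\end{equation}

\subsection{Energy estimates}

Fix a smooth function $\phi:[0,\infty)\to(0,\infty)$ with $\phi(x)=1/x$ for $x\ge1/4$. To a configuration we associate the 1-forms
\[
j=\op{Im}\langle\nabla\psi,\psi\rangle,\qquad b=a-\phi(|\psi|^2)\,j.
\]
The form $j$ is gauge invariant, so $b$ transforms like $a$. Below we write $\phi$ for $\phi(|\psi|^2)$.

\begin{lemma}
\label{lem:energy}
If $\epsilon_0$ is small enough, then the following hold for all $r\ge1$, $\lambda\in\NN$, $\nu\in\CC$, and all configurations.
\begin{description}
\item{(a)} $\|a-b\|_{L^2}\le C\E^{1/2}$ and $\|db\|_{L^1}\le C(\E+\delta+1)$.
\item{(b)} Both $-\int_Y\nu\wedge da$ and $-\int_Y\nu\wedge db$ are at least $\frac12\E-C(1+\delta)$.
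\item{(c)} $|\int_Ya\wedge da|\le Cr^{5/6}(\E+\delta+1)^{7/6}$.
\end{description}
\end{lemma}

\begin{proof}
Write $w=|Q-V|$, so that $|da|\le rw+|G|$. On a pair of orthonormal vectors, $dj$ equals the curvature term $\op{Im}\langle F^\nabla_{12}\psi,\psi\rangle$ minus $2\op{Im}\langle\nabla_1\psi,\nabla_2\psi\rangle$. Hence
\begin{equation}
\label{eqn:dj}
\left|dj-|\psi|^2da\right|\le|\nabla\psi|^2+C|\psi|^2.
\end{equation}
The functions $\phi$, $\phi|\psi|^2$ and $\phi'|\psi|^2$ are bounded. So $|a-b|\le C|\nabla\psi|$ and
\[
db=(1-\phi|\psi|^2)\,da+O(|\nabla\psi|^2+1).
\]
The factor $1-\phi|\psi|^2$ vanishes unless $|\psi|^2<1/4$, in which case $w\ge1/4$. Thus
\begin{equation}
\label{eqn:factor}
\left|1-\phi|\psi|^2\right|\le Cw.
\end{equation}
Since $w|G|\le rw^2+|G|^2/r$, this proves (a). It follows that for any 1-form $\eta$,
\begin{equation}
\label{eqn:test}
\left|\int_Y\eta\wedge da\right|\le C\|\eta\|_{C^0}(\E+\delta+1)+C\|d\eta\|_{C^0}\E^{1/2}.
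\end{equation}

Next, pair \eqref{eqn:weitz} with $\psi$, and use $\langle*da,Q\rangle=\langle*da,V\rangle+\langle G,Q-V\rangle+rw^2$. This gives the pointwise identity
\begin{equation}
\label{eqn:pointwise}
\begin{split}
|\nabla\psi|^2+rw^2={}&-\langle*da,V\rangle-\langle G,Q-V\rangle+\op{Re}\langle D^2\psi,\psi\rangle\\
&-\tfrac12d^*d|\psi|^2-\tfrac14\op{scal}|\psi|^2.
\end{split}
\end{equation}
Integrating, and using $|\psi|^2\le2+w$, we get
\[
-\int_YV\wedge da\ge\E-\delta-(\delta\E)^{1/2}-C(1+\E^{1/2}).
\]
Apply \eqref{eqn:test} to $\eta=\nu-V$, whose $C^1$ norm is at most $C\epsilon_0$. The constants so far are uniform as $\epsilon_0$ decreases. So for small $\epsilon_0$ we obtain $-\int_Y\nu\wedge da\ge\frac34\E-C(1+\delta)$. By (a), replacing $a$ by $b$ changes the left side by at most $C\E^{1/2}$. This proves (b).

Finally, $\|da\|_{L^2}^2\le2r(\E+\delta)$. Also $\|da\|_{H^{-3}}\le C(\E+\delta+1)$, by \eqref{eqn:test} and the embedding $H^3\subset C^1$. Part (c) now follows from
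\[
\left|\int_Ya\wedge da\right|\le C\|da\|_{H^{-1/2}}^2\le C\|da\|_{L^2}^{5/3}\|da\|_{H^{-3}}^{1/3}.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:flow}
Consider a flow line for a path $\lambda(t)$ in $\NN$.
\begin{description}
\item{(a)} We have $\dot b=dg+\beta$, with $\|g\|_{L^2}\le C\delta^{1/2}$ and $\|\beta\|_{L^1}\le C(\delta\E)^{1/2}$.
\item{(b)} There is a constant $\sigma_0>0$ such that if $\dot\lambda(t)=\sigma(t)\nu(t)$, with $\nu(t)\in\CC$ and $0\le\sigma(t)\le\sigma_0$, then
\[
\frac{d\A}{dt}\ge\frac\delta2+\sigma\left(\frac\E2-C\right).
\]
\end{description}
\end{lemma}

\begin{proof}
We have $\partial_tj=|\psi|^2\dot a+d\op{Im}\langle\dot\psi,\psi\rangle+2\op{Im}\langle\nabla\psi,\dot\psi\rangle$. Taking $g=-\phi\op{Im}\langle\dot\psi,\psi\rangle$, we get
\[
\dot b=dg+(1-\phi|\psi|^2)\dot a+O(|\nabla\psi||\dot\psi|).
\]
Since $\delta=r^{-1}\|\dot a\|^2_{L^2}+2\|\dot\psi\|^2_{L^2}$, part (a) follows from \eqref{eqn:factor} and Cauchy-Schwarz. Part (b) follows from \eqref{eqn:dA} and Lemma~\ref{lem:energy}(b).
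\end{proof}

\subsection{A point constraint}

Fix $\lambda\in\NN$ and an open coordinate ball $B\subset Y$. We define a function of configurations whose vanishing will force a closed characteristic to meet $B$.

Choose a smooth spinor $\psi^0$ near $\overline B$ with $Q(\psi^0)=V$. It is unique up to multiplication by a circle-valued function. Let
\[
b^0=-|\psi^0|^{-2}\op{Im}\langle\nabla^0\psi^0,\psi^0\rangle.
\]
This is the form $b$ of $(a,\psi^0)$ for any $a$. Choose a smooth function $\chi\ge0$, supported in $B$, with integral $1$ in the coordinates. For a 1-form $\eta$ on $B$, define
\[
(\Theta\eta)(x)=\int_B\chi(y)\left(\int_{[y,x]}\eta\right)dy,
\]
where $[y,x]$ is the straight segment. Then $\Theta(d\xi)=\xi-\int\chi\xi$. The operator $\Theta$ has an integral kernel bounded by a multiple of $|x-x'|^{-2}$, see \cite{IL}. So it is bounded on $L^1(B)$ and compact on $L^{4/3}(B)$. Define
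\[
e_B(\cc)=\int_B\chi\,e^{i\Theta(b-b^0)}\frac{\langle\psi,\psi^0\rangle}{(1+|\psi|^2)^{1/2}}\,dx.
\]
A gauge transformation equal to $e^{i\xi}$ on $B$ multiplies $e_B$ by $\exp(i\int\chi\xi)$. By Lemma~\ref{lem:flow}(a), there is a constant $C_B$, independent of $r$, such that along flow lines
\begin{equation}
\label{eqn:de}
\left|\frac{de_B}{dt}\right|\le C_B\left(\delta^{1/2}+(\delta\E)^{1/2}\right).
\end{equation}

\subsection{Convergence to orbit sets}

\begin{proposition}
\label{prop:limit}
For each $\lambda\in\NN$ there are a number $\A_0(\lambda)$ and a smooth closed 2-form $\kappa_\lambda$ with the following property. Let $r_n\to\infty$, and let $\lambda_n\to\lambda$ in $C^\infty$. Let $\cc_n$ be configurations whose energy and defect with respect to $(r_n,\lambda_n)$ satisfy $\E_n\le M$ and $\delta_n\to0$. Then after passing to a subsequence, there is an orbit set $\Gamma$ of $\lambda$, of length at most $C(M+1)$, such that:
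\begin{description}
\item{(a)} $-\int_Y\eta\wedge db_n\to2\pi\int_\Gamma\eta+\int_Y\eta\wedge\kappa_\lambda$ for every smooth 1-form $\eta$. In particular the real homology class of $\Gamma$ depends only on $\lambda$.
\item{(b)} $\A(\cc_n)\to2\pi\int_\Gamma\lambda+\A_0(\lambda)$.
\item{(c)} If $\Gamma$ is disjoint from $B$, then $|e_B(\cc_n)|$ has a positive limit.
\end{description}
\end{proposition}

\begin{proof}
{\em Step 1: a weak limit.\/} By Kato's inequality, $|\psi_n|$ is bounded in $H^1$, hence in $L^6$. By Lemma~\ref{lem:energy}(a), $da_n$ is bounded in $W^{-1,4/3}$. So in a Coulomb gauge with bounded harmonic part, $a_n$ is bounded in $L^{4/3}$. Then $\nabla^0\psi_n=\nabla\psi_n-ia_n\psi_n$ is bounded in $L^{12/11}$.

After passing to a subsequence, $a_n$ converges weakly in $L^{4/3}$ to some $a$, and $\psi_n$ converges to some $\psi$ almost everywhere and in $L^4$. It follows that $\nabla\psi_n$ converges weakly in $L^2$ to $(\nabla^0+ia)\psi$. The limit satisfies $Q(\psi)=V$ and $D\psi=0$. In particular $\psi$ is bounded and lies in $W^{1,4/3}$.

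On a ball, write $\psi=u\psi^0$ with $|u|=1$, and define a real 1-form $\vartheta\in L^{4/3}$ by $\bar u\,du=i\vartheta$. At each point, $i\psi^0$ and the spinors $\tau(\eta)\psi^0$ together span the spinor space over $\R$. So there are a unique smooth real 1-form $a^0$ and real function $f^0$ with $D_0\psi^0=(\tau(a^0)+if^0)\psi^0$. The equation $D\psi=0$ becomes
\[
(\tau(a^0-a-\vartheta)+if^0)\psi^0=0,
\]
so that $a=a^0-\vartheta$. Thus $\nabla\psi=u(\nabla^0+ia^0)\psi^0$. We conclude that $j_n$ converges weakly to the smooth form $j^0$ of $(a^0,\psi^0)$, and that $b_n$ converges weakly in $L^{4/3}$ to $b^0-\vartheta$. The forms $da^0$, $db^0$, $j^0$ and the current $d\vartheta$ do not depend on the choice of $\psi^0$, so they are defined on all of $Y$.

\medskip
{\em Step 2: integrality.\/} By Lemma~\ref{lem:energy}(a), $d\vartheta$ is a measure of mass at most $C(M+1)$. We use the following theorem \cite{JS,ABO}: if $u$ is a circle-valued $W^{1,1}$ function on a three-dimensional domain and $d\op{Im}(\bar u\,du)$ is a finite measure, then this measure is $2\pi$ times an integer multiplicity rectifiable 1-current. Hence $d\vartheta=2\pi\Gamma$ for an integral 1-cycle $\Gamma$.

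This gives (a), with $\kappa_\lambda=-db^0$. It also gives (b), with $\A_0(\lambda)=-\int_Y\lambda\wedge da^0$. Indeed the first term of $\A(\cc_n)$ tends to zero by Lemma~\ref{lem:energy}(c), and the third does because $\delta_n\to0$.

\medskip
{\em Step 3: $\Gamma$ is an orbit set.\/} Let $\vec\Gamma$ be the unit tangent of $\Gamma$ and $\|\Gamma\|$ its length measure. Pass to a subsequence so that the densities $|\nabla\psi_n|^2+r_nw_n^2$ converge to a measure $\mathfrak e$. In \eqref{eqn:pointwise}, the second and third terms on the right tend to zero as distributions, since $\delta_n\to0$. The last two have smooth limits. So the singular part of $\mathfrak e$ is $2\pi\langle\vec\Gamma,V\rangle\|\Gamma\|$.

On the other hand, \eqref{eqn:dj} and the inequality $\big||V_n|-|\psi_n|^2\big|\le w_n$ give
\[
\big||V_n|\,da_n-dj_n\big|\le|\nabla\psi_n|^2+r_nw_n^2+w_n|G_n|+C|\psi_n|^2.
\]
Here $w_n|G_n|\to0$ in $L^1$. Taking the limit and comparing singular parts, we obtain $|V|\,\|\Gamma\|\le\langle\vec\Gamma,V\rangle\|\Gamma\|$. Hence $\vec\Gamma=V/|V|$ almost everywhere. An integral 1-cycle is a sum of closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Fe}. Each of these curves is positively tangent to $V$, so it is a closed characteristic. There are finitely many because their lengths are bounded below.

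\medskip
{\em Step 4: the constraint.\/} If $\Gamma$ misses $B$, then on $B$ we can write $\vartheta=d\xi$ and $u=e^{i\xi}$. By compactness of $\Theta$, the functions $\Theta(b_n-b^0)$ converge strongly to $-\xi+\int\chi\xi$. Hence $|e_B(\cc_n)|\to\int\chi|V|(1+|V|)^{-1/2}>0$.
\end{proof}

\section{Floer homology and helicity}

\subsection{Monopole Floer homology}

With $\mu=r\lambda$ and $\Psi=\sqrt{2r}\,\psi$, the functional $-r\A$ is
\[
L_\mu(a,\Psi)=\frac12\int_Ya\wedge da+\int_Y\mu\wedge da+\frac12\int_Y\langle D\Psi,\Psi\rangle.
\]
This is the Chern-Simons-Dirac functional perturbed by the exact 2-form $d\mu$, and our flow lines are its downward gradient flow lines. For a generic small abstract perturbation $f$, the functional $L_\mu+f$ defines a $\Z$-graded complex over $\Z/2$. It is finite dimensional in each degree, and its homology is $\widehat{HM}_*(Y,\mathfrak s)$. We take the norm on abstract perturbations to dominate $\sup|f|$.

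We use the following facts from \cite{KM}. For exact 2-form perturbations see \cite[\S3]{T1} and \cite[\S2]{HT2}; the contact condition plays no role in these facts.

\begin{description}
\item{(Generators)} The generators are the irreducible critical points and the boundary-unstable reducible ones. Up to a fixed constant, the degree of an irreducible generator is minus the spectral flow of the extended Hessian from a fixed reference configuration. For a boundary-unstable generator, the corresponding quantity is an upper bound for the degree, up to a fixed constant.

\item{(Continuation)} Given a generic path of perturbations $(\mu(t),f_t)$, constant for $|t|$ large, counting flow lines of index $0$ gives a chain map inducing the canonical isomorphism on homology. In a range of degrees with no reducible generators, only irreducible flow lines are counted.

\item{($U$ map)} Evaluating gauge transformations at a point defines a complex line bundle on the space of irreducible configurations modulo gauge. Count instead the flow lines of index $2$ for which $\cc(0)$ is a zero of a generic section of this bundle. The resulting chain map induces the canonical isomorphism composed with $U$; see \cite[\S25]{KM} and \cite[\S4.11]{KMOS}.

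\item{(Nontriviality)} There are nonzero classes $x_k\in\widehat{HM}_{d_0-2k}(Y,\mathfrak s)$, for $k\ge1$, with $Ux_k=x_{k+1}$. See \cite[Lem.\ 33.3.9, Cor.\ 35.1.4]{KM}; this is dual to the sequence in \cite[Cor.\ 2.2]{CGH}.
\end{description}

The character $\exp(i\int\chi\xi)$ is homotopic to evaluation at a point. So we may use an arbitrarily small perturbation of $e_B$ as the section defining $U$.

\subsection{The degree of a solution}

The next lemma is a version of Taubes's spectral flow estimate \cite[\S5]{T1}, with the error term of \cite{CGS}.

\begin{lemma}
\label{lem:degree}
Let $r\ge1$ and $\lambda\in\NN$, and let $(a,\psi)$ be a solution. Then $|\psi|\le C$ and $|da|\le Cr$. If $(a,\psi)$ is a limit, as $f\to0$, of generators of degree $d$, then
\[
d+\frac1{4\pi^2}\int_Ya\wedge da\le Cr^{3/2}.
\]
If these generators are irreducible, the left side is also at least $-Cr^{3/2}$.
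\end{lemma}

\begin{proof}
By \eqref{eqn:weitz}, $\frac12d^*d|\psi|^2\le|\psi|^2(C+2r-r|\psi|^2)$. The maximum principle bounds $|\psi|$, and hence $|da|/r$.

Multiply the metric by $r$, so that the volume is $O(r^{3/2})$. The curvature $da$ is now bounded. Elliptic bootstrapping on unit balls bounds its derivatives up to any fixed order, provided $m$ is large enough. Let $D'$ be the rescaled Dirac operator. Heat kernel bounds give $\op{Tr}e^{-D'^2}\le Cr^{3/2}$. So for each fixed $c$, the operator $D$ has $O(r^{3/2})$ eigenvalues in $[-c\sqrt r,c\sqrt r]$.

We bound the eta invariant as in \cite{CG}. We have
\[
\eta(D)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\op{Tr}\left(D'e^{-tD'^2}\right)dt.
\]
The part of this integral with $t\ge1$ is at most $\op{Tr}e^{-D'^2}$ in absolute value. For $t\le1$, the pointwise trace of the kernel of $D'e^{-tD'^2}$ is $O(t^{1/2})$ by \cite[Thm.\ 2.4]{BF}, with a constant controlled by finitely many derivatives of the metric and the curvature. Hence $|\eta(D)|\le Cr^{3/2}$. By the Atiyah-Patodi-Singer formula \cite{APS}, the real spectral flow from $D_0$ to $D$ is therefore
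\[
\frac1{4\pi^2}\int_Ya\wedge da+O(r^{3/2}).
\]
(For the sign, compare \cite[\S4]{T2}.)

The extended Hessian is the direct sum of $D$ and a fixed first order elliptic operator, plus a zeroth order term bounded by $C|\Psi|\le C\sqrt r$. By the eigenvalue count above, and Weyl's law for the fixed operator, this term changes the spectral flow by $O(r^{3/2})$. For the same reason the extended Hessian has kernel of dimension $O(r^{3/2})$. This bounds the further change on passing to a nearby critical point for small $f$. The lemma now follows from (Generators).
\end{proof}

A reducible solution has $da=-r\,d\lambda$, so $\int_Ya\wedge da=r^2\hel(\lambda)$. Since the helicity is bounded below on $\NN$, there is a constant $K$ with the following property: if $r\ge K\sqrt k$ and $f$ is small enough, then there are no reducible generators of degree at least $d_0-2k-3$. This is the only use of the helicity. We will increase $K$ once more below.

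\subsection{Min-max values}

For $r\ge K\sqrt k$ and $\lambda\in\NN$, let $\ell_k(\mu,f)$ be the minimum, over cycles representing $x_k$, of the maximum of $L_\mu+f$ on the generators in the cycle. Define
\[
v_k(r,\lambda)=-\frac1r\lim_{f\to0}\ell_k(r\lambda,f).
\]

\begin{lemma}
\label{lem:minmax}
The limit exists and is continuous in $(r,\lambda)$. Moreover:
\begin{description}
\item{(a)} There is a solution with $\A=v_k(r,\lambda)$ and $|\int_Ya\wedge da|\le C(k+r^{3/2})$.
\item{(b)} Let $k'\in\{k,k+1\}$ and $r\ge K\sqrt{k'}$. Let $\lambda(t)$, $t\in[-T,T]$, be a smooth path in $\NN$ which is constant near the endpoints. Then there is a flow line with
\[
\A(\cc(-T))\ge v_k(r,\lambda(-T)),\qquad\A(\cc(T))\le v_{k'}(r,\lambda(T)).
\]
If $k'=k+1$, we can also require $e_B(\cc(0))=0$ for any given $e_B$.
\item{(c)} Let $(r(t),\lambda(t))$ be a real analytic path in the domain of $v_k$, defined on a compact interval, with $\lambda(t)$ in a finite dimensional space of forms. Then outside a finite set of $t$, the function $v_k(r(t),\lambda(t))$ is $C^1$, and
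\[
\frac{dv_k}{dt}=\frac{\dot r}{2r^2}\int_Ya\wedge da-\int_Y\dot\lambda\wedge da
\]
for every solution with $\A=v_k$.
\end{description}
\end{lemma}

\begin{proof}
Take a path of perturbations from $(\mu_-,f_-)$ to $(\mu_+,f_+)$, and an optimal cycle for $x_k$ at the first end. Its image under the continuation map, or under the $U$ map, represents $x_{k'}$. So there is a flow line which starts at a value at most $\ell_k(\mu_-,f_-)$ and ends at a value at least $\ell_{k'}(\mu_+,f_+)$. Along it,
\[
\frac d{dt}(L_\mu+f)=-\|(\dot a,\dot\Psi)\|_{L^2}^2+\int_Y\dot\mu\wedge da+\dot f.
\]
By \eqref{eqn:weitz}, the squared $L^2$ norm of the gradient of $L_\mu$ is
\[
\int_Y\left(|d(a+\mu)|^2+|\nabla\Psi|^2+\tfrac14|\Psi|^4+\tfrac14\op{scal}|\Psi|^2-\langle*d\mu,Q(\Psi)\rangle\right).
\]
For small $f$, the gradient of $f$ has $L^2$ norm at most $1+\|\Psi\|_{L^2}$. Hence $\|da\|_{L^2}\le C_\mu(1+\|(\dot a,\dot\Psi)\|_{L^2})$, with $C_\mu$ locally bounded in $\mu$.

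Take $k'=k$ and a nearly linear path of unit duration. We see that $\ell_k(\mu_+,f_+)-\ell_k(\mu_-,f_-)$ is bounded above by a quantity tending to zero with $\mu_+-\mu_-$ and $f_\pm$. By symmetry, the limit exists and is continuous.

For (b), use the given path $\mu=r\lambda(t)$ and let the abstract perturbations, and the perturbation of $e_B$, tend to zero. The estimates above bound the energy of the flow lines on finite cylinders. So the compactness theorem of \cite{KM} gives the required limit. For (a), take a limit of generators realizing $\ell_k$ and apply Lemma~\ref{lem:degree}.

For (c), work in the Coulomb slice. There $\A$ is a polynomial depending analytically on $t$, with Fredholm Hessian, and its critical points are the solutions. The set of pairs $(t,\cc)$ with $\cc$ a solution is compact modulo gauge. By Lyapunov-Schmidt reduction it is covered, modulo gauge, by finitely many compact semianalytic subsets of finite dimensional analytic manifolds. Stratify these into finitely many analytic strata \cite{BM}. On each stratum, $d\A=(\partial_t\A)\,dt$.

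It follows that the image of the solutions under $(t,\A)$ is a compact subanalytic subset of $\R^2$ of dimension at most one. So after removing finitely many values of $t$, this image is a finite union of disjoint analytic graphs, and $t$ is a submersion on every stratum. On each remaining interval, the continuous function $v_k$ follows one graph. Any solution over this graph lies on a curve in its stratum parametrized by $t$, and this curve projects into the graph. Hence the slope of the graph is $\partial_t\A$ at that solution, which is the stated formula.
\end{proof}

\subsection{Growth of the min-max values}

For contact forms, Taubes bounds $v_k$ as $r\to\infty$ by using the fact that the action controls the energy. This fails in our setting. Instead we let $\lambda$ drift in the direction $\nu_*$ as $r$ varies, so that the drift absorbs the energy term.

\begin{proposition}
\label{prop:growth}
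If $K$ is large enough, then $|v_k(R,\lambda)|\le C\sqrt k$ for all $\lambda\in\NN'$ and $R\ge K\sqrt k$.
\end{proposition}

\begin{proof}
For a solution as in Lemma~\ref{lem:minmax}(a), take the geometric mean of the bound there and the bound in Lemma~\ref{lem:energy}(c), with weights $1/7$ and $6/7$. This gives
\[
\frac1{2r^2}\left|\int_Ya\wedge da\right|\le p(r)(\E+1),\qquad
p(r)=C_1\left(k^{1/7}r^{-9/7}+r^{-15/14}\right),
\]
with $C_1$ independent of $k$ and $K$. The integral of $p$ over $[K\sqrt k,\infty)$ is $O(K^{-1/14})$, uniformly in $k$. So for large $K$, the two paths
\[
\lambda^\pm(r)=\lambda\pm\left(2\int_r^Rp\right)\nu_*,\qquad K\sqrt k\le r\le R,
\]
stay in $\NN$. By Lemmas~\ref{lem:minmax}(c) and \ref{lem:energy}(b), for all but finitely many $r$,
\[
\pm\frac d{dr}v_k(r,\lambda^\pm(r))\le p(r)(\E+1)+2p(r)\int_Y\nu_*\wedge da\le Cp(r).
\]
Integrating gives
\[
\pm v_k(R,\lambda)\le\pm v_k\big(K\sqrt k,\lambda^\pm(K\sqrt k)\big)+C.
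\]
Finally, every solution has $|\A|\le Cr$, because $|da|\le Cr$. At $r=K\sqrt k$ this bounds the right side by $C\sqrt k$.
\end{proof}

\begin{corollary}
\label{cor:ck}
There are a sequence $r_n\to\infty$ and functions $c_k:I\to\R$ such that $v_k(r_n,\lambda_s)\to c_k(s)$ for all $k$ and $s$. Each $c_k$ is differentiable almost everywhere, and
\begin{equation}
\label{eqn:ck}
c_k(s)\le c_{k+1}(s),\qquad|c_k(s)|\le C\sqrt k.
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemmas~\ref{lem:minmax}(b) and \ref{lem:flow}(b) to a path $\lambda_{s(t)}$ with $0\le\dot s\le\sigma_0$. This shows that $v_k(r,\lambda_s)+Cs$ is nondecreasing in $s$. A constant path gives $v_k\le v_{k+1}$. Now use Proposition~\ref{prop:growth}, Helly's selection theorem with a diagonal argument, and Lebesgue's theorem on monotone functions.
\end{proof}

\section{The key lemma}

To pass from a level to its perturbations, we need gaps in the set of periods.

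\begin{lemma}
\label{lem:sard}
For almost every $s\in I$, the numbers $\int_\Gamma\dot\lambda_s$, for $\Gamma$ an orbit set of $\lambda_s$, form a closed set of measure zero.
\end{lemma}

\begin{proof}
Closedness follows from the Arzel\`a-Ascoli theorem. Let $\Phi^T$ be the flow on $I\times Y$ of the vector field $X$ with $\Omega(X,\cdot)=-ds$. It directs the characteristics and satisfies $\dot\lambda_s(X)=1$. For $n\ge1$, let
\[
Z=\{(s,y_1,T_1,\ldots,y_n,T_n)\mid T_i>0,\ \Phi^{T_i}(s,y_i)=(s,y_i)\}.
\]
By Fubini's theorem, it suffices to show that $F=(s,\sum_iT_i)$ maps $Z$ to a null subset of $\R^2$.

Given $z\in Z$, choose a submanifold $W$ of least dimension containing a neighborhood of $z$ in $Z$. By the Lindel\"of property, applied to each value of this dimension, countably many $W$ suffice for all $z$. By minimality, any smooth function which vanishes on $Z$ near $z$ has differential zero on $T_zW$. So if $u\in T_zW$ and $u_i$ denotes its $(s,y_i)$ component, then
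\[
d\Phi^{T_i}(u_i)=u_i-dT_i(u)X.
\]
Applying this to two vectors, and using that $\Phi^{T_i}$ preserves $\Omega$, we find that $dT_i\wedge ds=0$ on $T_zW$. Thus $z$ is a critical point of $F|_W$, and Sard's theorem finishes the proof.
\end{proof}

Call $s\in I$ {\em good\/} if the conclusion of Lemma~\ref{lem:sard} holds at $s$ and every $c_k$ is differentiable at $s$. Almost every $s$ is good. Both theorems will follow from the next lemma, which takes the place of \cite[Lem.\ 3.1]{CGH}.

\begin{lemma}
\label{lem:key}
Let $s$ be good and let $k\ge1$. There is a constant $M$ such that for every $\epsilon>0$, every $\lambda$ in a sufficiently small $C^\infty$ neighborhood of $\lambda_s$ has the following properties.
\begin{description}
\item{(a)} There is an orbit set $\Gamma$ of $\lambda$, of length at most $M$, with
\[
\left|2\pi\int_\Gamma\lambda+\A_0(\lambda)-c_k(s)\right|\le\epsilon.
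\]
\item{(b)} If $c_{k+1}(s)=c_k(s)$, then either all characteristics of $\lambda$ are closed, or $\lambda$ has orbit sets $\Gamma_\pm$ with
\[
0<\int_{\Gamma_+}\lambda-\int_{\Gamma_-}\lambda\le\epsilon,\qquad
\left|\int_{\Gamma_+}\dot\lambda_s-\int_{\Gamma_-}\dot\lambda_s\right|\le\epsilon.
\]
\end{description}
The real homology class of $\Gamma$ and of $\Gamma_\pm$ depends only on $\lambda$.
\end{lemma}

\begin{proof}
Assume $\epsilon\le1$. Put $k'=k$ for (a) and $k'=k+1$ for (b), so that $c_{k'}(s)=c_k(s)$ in both cases. The constants $M_1,M_2,M_3$ below depend on $s$ and $k$, but not on $\epsilon$, $h$, $\lambda$, $n$ or $B$.

\medskip
{\em Step 1: flow lines with small total defect.\/} Let $h>0$ be small, and let $\lambda\in\NN$ satisfy $\|\lambda-\lambda_s\|_{C^1}<h\epsilon_0/2$. Then $(\lambda-\lambda_{s-h})/h$ and $(\lambda_{s+h}-\lambda)/h$ lie in $\CC$. For $n\ge2$, choose a smooth path, constant near its endpoints, which
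\begin{itemize}
\item moves along the straight segment from $\lambda_{s-h}$ to $\lambda$ during $[-n-1,-n]$,
\item stays at $\lambda$ during $[-n,n]$, and
\item moves along the straight segment from $\lambda$ to $\lambda_{s+h}$ during $[n,n+1]$.
\end{itemize}
We can arrange that its velocity is $\sigma(t)\nu(t)$, where $\nu(t)\in\CC$, $0\le\sigma\le2h\le\sigma_0$, and $\sigma$ has integral $h$ on each outer interval.

Let $\cc_n(t)$ be the flow line given by Lemma~\ref{lem:minmax}(b) with $r=r_n$. For (b), we also fix a ball $B$, define $e_B$ using $\lambda$, and require $e_B(\cc_n(0))=0$. By differentiability, $c_k(s-h)$ and $c_{k'}(s+h)$ are both $c_k(s)+O(h)$. So Lemma~\ref{lem:flow}(b) gives, for all large $n$,
\begin{equation}
\label{eqn:budget}
\int(\delta+\sigma\E)\,dt\le M_1h,\qquad|\A(\cc_n(t))-c_k(s)|\le M_1h\quad\text{for all }t.
\end{equation}
Since $\sigma$ has integral $h$ on $[-n-1,-n]$, there is a time $t_0$ in this interval at which $\E+\delta\le3M_1$. Define
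\[
P(\cc)=-\int_Y\dot\lambda_s\wedge db,
\]
and write $P(t)=P(\cc_n(t))$. By Lemma~\ref{lem:energy}(a), $|P(t_0)|\le M_2$. By Lemma~\ref{lem:energy}(b), for any configuration,
\begin{equation}
\label{eqn:EP}
|P|\le M_2+1\quad\Longrightarrow\quad\E\le M_3(1+\delta).
\end{equation}

\medskip
{\em Step 2: a bound on the energy at all times.\/} We claim that if $h$ is small, and $\lambda$ is close enough to $\lambda_s$ depending on $h$, then for large $n$,
\begin{equation}
\label{eqn:barrier}
|P(t)-P(t_0)|\le\epsilon\quad\text{for all }t.
\end{equation}
The argument is in the spirit of the crossing energy estimates of \cite{GG}. Let $\Sigma$ be the set of numbers $2\pi\int_\Gamma\dot\lambda_s+\int_Y\dot\lambda_s\wedge\kappa_{\lambda_s}$, where $\Gamma$ is an orbit set of $\lambda_s$. Since $s$ is good, $\Sigma$ is closed and nowhere dense. So we can choose finitely many closed intervals $J_i\subset[-M_2-1,M_2+1]\setminus\Sigma$ of positive length, such that every subinterval of $[-M_2-1,M_2+1]$ of length $\epsilon$ contains one of them.

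There are a number $\delta_0>0$ and a convex $C^\infty$ neighborhood $\mathcal U$ of $\lambda_s$ with the following property: for $r\ge1/\delta_0$ and any form in $\mathcal U$, every configuration with $P\in\bigcup_iJ_i$ has $\delta\ge\delta_0$. Otherwise \eqref{eqn:EP} and Proposition~\ref{prop:limit}(a) would produce a point of $\Sigma\cap\bigcup_iJ_i$.

Take $h$ small and $\lambda$ close to $\lambda_s$, so that our path lies in $\mathcal U$. While $P(t)\in J_i$, Lemma~\ref{lem:flow}(a) and \eqref{eqn:EP} give
\[
\left|\frac{dP}{dt}\right|\le C(\delta\E)^{1/2}\le C\left(M_3(1+\delta_0^{-1})\right)^{1/2}\delta.
\]
So for $P(t)$ to cross $J_i$, the integral $\int\delta\,dt$ must exceed a positive constant which does not depend on $h$, $\lambda$, $n$ or $B$. For small $h$ this contradicts \eqref{eqn:budget}. This proves \eqref{eqn:barrier}.

Now fix such an $h$, with $M_1h\le\epsilon$, and such a $\lambda$. By \eqref{eqn:EP}, we have $\E\le M_3(1+\delta)$ along the whole flow line.

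\medskip
{\em Step 3: the orbit sets.\/} By \eqref{eqn:budget} there are times $t_n^-\in[-n,-1]$ and $t_n^+\in[1,n]$ at which $\delta\le M_1h/(n-1)$. Apply Proposition~\ref{prop:limit} to $\cc_n(t_n^\pm)$, with the constant sequence $\lambda$. We obtain orbit sets $\Gamma_\pm$ of $\lambda$. Their lengths are bounded by a constant $M$ depending only on $M_3$, and their homology class depends only on $\lambda$. By \eqref{eqn:budget} and Proposition~\ref{prop:limit}(b), either of them satisfies (a).

Now consider (b). By \eqref{eqn:barrier} and Proposition~\ref{prop:limit}(a), the integrals of $\dot\lambda_s$ over $\Gamma_+$ and $\Gamma_-$ differ by at most $\epsilon$. By \eqref{eqn:dA} and \eqref{eqn:budget},
\[
2\pi\left(\int_{\Gamma_+}\lambda-\int_{\Gamma_-}\lambda\right)=\lim_{n\to\infty}\int_{t_n^-}^{t_n^+}\delta\,dt\in[0,2\epsilon].
\]
If this number is positive for some ball $B$, the second alternative in (b) holds.

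Suppose instead that it is zero for every $B$. Then $\int_0^1\delta\,dt\to0$, so there are times $t_n\in[0,1]$ at which $\delta\to0$. By \eqref{eqn:de}, the bound $\E\le M_3(1+\delta)$, and the constraint $e_B(\cc_n(0))=0$, we have $e_B(\cc_n(t_n))\to0$. So Proposition~\ref{prop:limit}(c) gives a closed characteristic of $\lambda$ of length at most $M$ which meets $B$. The union of the closed characteristics of length at most $M$ is closed, and we have shown that it meets every ball. Hence it is all of $Y$.
\end{proof}

\section{Proofs of theorems}

By \S\ref{sec:setting}, it is enough to verify the conclusions of the two theorems at each good $s$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $s$ be good. Suppose that there are forms $\lambda^{(n)}\to\lambda_s$ in $C^\infty$, each with at most one closed characteristic. We denote it by $\gamma_n$ when it exists. There is $T_0>0$ such that $\int_\gamma\dot\lambda_s\ge T_0$ for every closed characteristic $\gamma$ of a form in $\NN$.

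We first show that $c_{k+1}(s)>c_k(s)$ for every $k$. If not, then equality holds by \eqref{eqn:ck}. Apply Lemma~\ref{lem:key}(b) with $\epsilon<T_0$ to $\lambda^{(n)}$ for large $n$. The first alternative is excluded. In the second, each of $\Gamma_\pm$ is empty or a multiple of $\gamma_n$, so the bound on the integrals of $\dot\lambda_s$ forces $\Gamma_+=\Gamma_-$. This contradicts the strict inequality between their actions.

Next, Lemma~\ref{lem:key}(a) gives orbit sets $\Gamma_{k,n}$ of $\lambda^{(n)}$, with lengths bounded for each $k$, such that
\[
c_{k+1}(s)-c_k(s)=\lim_{n\to\infty}2\pi\left(\int_{\Gamma_{k+1,n}}\lambda^{(n)}-\int_{\Gamma_{k,n}}\lambda^{(n)}\right).
\]
For $k=1$ the left side is nonzero. So $\gamma_n$ exists for large $n$ and has bounded length. Pass to a subsequence so that its action converges to a number $A$. For each $k$, the multiplicity of $\gamma_n$ in $\Gamma_{k,n}$ is bounded in $n$. Hence $c_{k+1}(s)-c_k(s)$ is a positive element of $2\pi A\Z$. Thus $A\ne0$ and
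\[
c_k(s)\ge c_1(s)+2\pi|A|(k-1),
\]
which contradicts \eqref{eqn:ck}.

This proves the first assertion. The set of $s$ for which the first assertion holds is open, and this gives the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ham}]
The critical values of $H$ form a closed set of measure zero. Over each complementary interval $I$, the preimage is a finite union of products $I\times Y$, with $H=s$. On such a product $\Omega$ is exact. After subtracting the differential of a function, we can take a primitive with no $ds$ component. This primitive is a family $\lambda_s$ with $\Omega=ds\wedge\dot\lambda_s+d\lambda_s$. It is a thickening for one orientation of $Y$, and its closed characteristics are the closed Hamiltonian orbits. Now apply Theorem~\ref{thm:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $s$ be good. Suppose that not all characteristics of $\lambda_s$ are closed, and that $\mathcal P(\lambda_s)$ is not dense. Then $\mathcal P(\lambda_s)\subset T\Z$ for some $T>0$. Apply Lemma~\ref{lem:key} with $\lambda=\lambda_s$, recalling that the orbit sets it produces are all homologous. Part (b), with $\epsilon<T$, shows that $c_{k+1}(s)>c_k(s)$. Part (a), with $\epsilon\to0$, shows that $c_{k+1}(s)-c_k(s)\in2\pi T\Z$. So $c_k(s)$ grows at least linearly, contradicting \eqref{eqn:ck}.

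For the last assertion, suppose that there are finitely many closed characteristics, say $N$. Their null-homologous combinations form a free abelian group of rank $N-q$. This group surjects onto the dense group $\mathcal P(\lambda_s)$, so $N-q\ge2$.
\end{proof}

\end{document}
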